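\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{}
\newtheorem*{notation}{Notation and Terminology}
\numberwithin{equation}{section}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\Kb}{\overline{K}}
\DeclareMathOperator{\trdeg}{trdeg}
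\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}

\title[Dense orbits in positive characteristic]
{Surjective endomorphisms of projective surfaces in positive characteristic: dense orbits and the Frobenius exception}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a surjective endomorphism of a projective surface over an algebraically closed field $\bk\neq\Fb$ of characteristic $p>0$.
We show that $f$ has infinitely many disjoint Zariski-dense orbits, with exactly two exceptions:
$f$ has a non-constant invariant rational function;
or $\bk$ has transcendence degree one and an iterate of $f$ is semiconjugate to a Frobenius map of the plane.
This removes the hypothesis on the characteristic from the dense orbit theorem of Jia, Xie and Zhang,
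and proves the conjecture of Ghioca and Saleh for endomorphisms of projective surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Unless we say otherwise, the base field $\bk$ is algebraically closed of characteristic $p>0$, and its transcendence degree $\trdeg\bk$ over $\F_p$ is positive.
An endomorphism $f$ of a surface $X$ is of \emph{Frobenius type} if there are an integer $m\geq1$, a power $Q>1$ of $p$, and $\varphi_1,\varphi_2\in\bk(X)$, algebraically independent over $\bk$, with
\[
\varphi_1\circ f^m=\varphi_1^Q,\qquad \varphi_2\circ f^m=\varphi_2^Q .
\]
Our main result says exactly when dense orbits exist.

\begin{theorem}\label{thm:main}
For a surjective endomorphism $f\colon X\to X$ of a projective surface over $\bk$, one of the following holds.
\begin{enumerate}
\item There is a non-constant $\psi\in\bk(X)$ with $\psi\circ f=\psi$.
\item $\trdeg\bk=1$ and $f$ is of Frobenius type.
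\item Every dense open subset of $X$ contains infinitely many pairwise disjoint Zariski-dense forward orbits.
\end{enumerate}
In cases \textup{(1)} and \textup{(2)}, no orbit is Zariski-dense.
\end{theorem}

\begin{remark}
The surface may be singular, the map may be inseparable or wildly ramified, and neither has to be defined over a finite field.
The field $\Fb$ has to be excluded, since all orbits over it are finite.
The Frobenius map of $\PP^2$ shows that case (2) occurs.
\end{remark}

Jia, Xie and Zhang proved that (1) or (3) holds in characteristic zero \cite[Theorem~1.11]{JXZ}.
Together with their result we obtain:

\begin{corollary}\label{cor:all}
Let $\bk$ be an algebraically closed field of any characteristic, not algebraic over a finite field.
Let $f$ be a surjective endomorphism of a projective surface over $\bk$ which is not purely inseparable of degree greater than one.
Then \textup{(1)} or \textup{(3)} of Theorem~\ref{thm:main} holds.
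\end{corollary}

Theorem~\ref{thm:main} is motivated by the following form of the Zariski dense orbit conjecture, due to Ghioca and Saleh \cite{GS1,GS2,GS3}.

\begin{conjecture}\label{conj:GS}
Let $f$ be a dominant rational self-map of a variety $X$ over $\bk$, without non-constant invariant rational functions.
Then either $f$ has a well-defined Zariski-dense orbit, or an iterate of $f$ is semiconjugate, by a dominant rational map, to a Frobenius map of a variety of dimension greater than $\trdeg\bk$ defined over a finite field.
\end{conjecture}

Thus we settle Conjecture~\ref{conj:GS} for endomorphisms of projective surfaces.
We do not settle it for rational self-maps of surfaces or in higher dimension, and we make no claim about the adelic refinement proved in \cite{JXZ} in characteristic zero.

\medskip\noindent
\textbf{Ingredients of the proof.}
Recall that $f$ is \emph{int-amplified} if $f^*H-H$ is ample for some ample Cartier divisor $H$.
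Most of the work goes into the following statement.

\begin{theorem}\label{thm:intamp}
An int-amplified endomorphism of a projective surface over $\bk$, of separable degree greater than one, satisfies \textup{(3)} of Theorem~\ref{thm:main}.
\end{theorem}

If an infinite orbit is not dense, its closure contains a cycle of curves.
Hilbert irreducibility lets us arrange that $f$ has full separable degree on many consecutive curves of the cycle.
In characteristic zero, $p$-adic interpolation would bound the length of the cycle, and this would finish the proof.
In characteristic $p$ that tool is missing (cf.~\cite[\S1]{Xie21}), and we have no a priori bound for the power of $p$ dividing the length.
We use instead that periodic curves have irreducible reduction, whatever their period.
The argument then depends on the differential of $f$:
we count points on the reduction when $d(f^2)=0$,
use a height inequality for the other inseparable maps,
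apply purity of the branch locus when $f$ is separable and ramified along a curve,
and use a Frattini argument when $f$ is \'etale in codimension one.

Several ideas come from earlier work.
The use of Hilbert irreducibility to put a whole fibre of $f$ into an orbit closure appears, in characteristic zero, in Xu's paper \cite{Xu}.
Lemma~\ref{lem:pcf} follows the construction of good fixed points in \cite{Xie19,JXZ}.
Lemma~\ref{lem:special} adapts the arguments on invariant hypersurfaces in \cite{BRS,Can}.
The link between total invariance and good reduction is classical on $\PP^1$ (cf.~\cite{FRL}), and the Frattini argument is Serre's \cite[\S10.6]{Ser}.

\begin{remark}
We list the closest known results.
\begin{enumerate}
\item Over uncountable fields, dense orbits exist as soon as there is no invariant function; see \cite{AC}, and \cite{BGR} for arbitrary characteristic.
It suffices that $\bk$ have transcendence degree at least $\dim X$ over a field of definition \cite[\S1.2]{Xie21}.
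\item In characteristic zero, endomorphisms of smooth projective surfaces are treated in \cite{Xie19}, singular surfaces in \cite{JXZ}, and birational maps over $\overline{\mathbb{Q}}$ whose first dynamical degree exceeds the third in \cite{MX}.
\item In characteristic $p$, Xie \cite[\S1.2]{Xie21} treats automorphisms of projective surfaces, and endomorphisms of smooth projective varieties whose first dynamical degree exceeds all the others.
For surfaces, neither class contains an int-amplified map.
Section~\ref{sec:special} recovers these surface cases by a similar method.
\item Ghioca and Saleh treat regular self-maps of tori and of split semiabelian varieties defined over $\Fb$, and group endomorphisms of $\mathbb{G}_a^N$ defined over $\Fb$ \cite{GS1,GS2,GS3}.
\end{enumerate}
\end{remark}

\section{Preliminaries}

\begin{notation}
Varieties, and in particular curves, are irreducible.
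Throughout, $f$ is a surjective endomorphism of a projective surface $X$.

\smallskip\noindent
\begin{tabular}{@{}p{6em}p{28em}}
$d$, $d_s$ & the degree and the separable degree of $f$\\
$N^1(X)$ & real Cartier divisors modulo numerical equivalence\\
$\delta$ & the spectral radius of $f^*$ on $N^1(X)$\\
$\bk(X)^f$ & the field of $f$-invariant rational functions\\
$\tV$ & the normalisation of a curve $V$\\
$K_v$, $O_v$, $\F_v$ & the completion of a field $K$ at $v$, its valuation ring, and its residue field
\end{tabular}

\smallskip\noindent
If a curve $V$ has period $r$, its \emph{return map} is the endomorphism of $\tV$ induced by $f^r$.
We say that $f$ has the \emph{DO-property} if it satisfies (3) of Theorem~\ref{thm:main}.
\end{notation}

The next lemma is standard (cf.~\cite{Men}).

\begin{lemma}\label{lem:num}
Let $X$ be normal. Then $f$ is finite, and the following hold.
\begin{enumerate}
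\item $d\leq\delta^2$, and $f^*D\equiv\delta D$ for some nef class $D\neq0$.
\item $f$ is int-amplified if and only if $d>\delta$.
\item If the return map of a curve of period $r$ has degree $e$, then $e^{1/r}$ is the modulus of an eigenvalue of $f^*$ on $N^1(X)$.
If $f$ is int-amplified, then $1<e<d^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $f^*$ multiplies the intersection form by $d$.
So it is bijective, $f$ contracts no curve, and the set of eigenvalues is stable under $\lambda\mapsto d/\lambda$.
Also $f^*$ maps the nef cone onto itself, and the Perron--Frobenius theorem gives $D$.
This proves (1).

If $f^*H-H$ is ample, then $d\,(D\cdot H)=\delta\,(D\cdot f^*H)>\delta\,(D\cdot H)$.
Conversely, if $d>\delta$, all eigenvalues have modulus greater than one.
For an ample $H_0$, the class $H=\sum_{j\geq1}(f^*)^{-j}H_0$ is then ample and rational, and $f^*H-H\equiv H_0$.
For (3), intersection with the curve is an eigenvector of the transpose of $(f^r)^*$, with eigenvalue $e$.
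\end{proof}

\begin{lemma}\label{lem:transfer}
The map $f$ has the DO-property if an iterate $f^m$ has it, or if a lift of $f$ through a generically finite surjective morphism $\pi\colon X'\to X$ has it.
\end{lemma}

\begin{proof}
Let $U\subseteq X$ be dense and open; we may assume that $\pi$ is finite and flat over $U$.
Apply the hypothesis to $\bigcap_{i<m}f^{-i}(U)$, respectively to $\pi^{-1}(U)$.
Having intersecting forward orbits is an equivalence relation.
Among the points obtained, at most $m$, respectively $\deg\pi$, can give the same class for $f$.
\end{proof}

\begin{setup}[\textbf{Models}]\label{set:model}
Suppose that $X$ is normal and $\trdeg\bk<\infty$.
Choose a finitely generated $\F_p$-algebra $A\subset\bk$ whose fraction field $K$ has algebraic closure $\bk$,
and a flat model $\cX$ of $X$, embedded in a projective space over $A$, with geometrically integral and normal fibres, to which $f$ extends as a finite surjective endomorphism.
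Let $\cX^\circ$ be its smooth locus over $A$.
Choose a dense open subset $\cW\subseteq\cX^\circ$ over which $f$ is a finite radicial map followed by a finite \'etale map of degree $d_s$.
After localising $A$, every fibre meets $\cW$.

A valuation ring $O\supseteq A$ of $\bk$ gives a special fibre $\overline X$ and a reduction map $x\mapsto\bar x$ on $X(\bk)$.
This map commutes with $f$ and sends proper closed subsets into proper closed subsets.
The points with a given smooth reduction form a nonempty open set for the valuation topology.
Recall that nonempty open sets for this topology are Zariski-dense, and that finite flat maps are open for it, by continuity of roots.
\end{setup}

\begin{lemma}\label{lem:crit}
In the situation of \ref{set:model}, each of the following implies the DO-property.
\begin{enumerate}
\item The endomorphism of $\overline X$ has the DO-property.
\item The residue field of $O$ is $\Fb$, and there is a dense open $W\subseteq\overline X$ such that every periodic point whose cycle lies in $W$ is the reduction of a point with dense orbit.
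\end{enumerate}
\end{lemma}

\begin{proof}
An orbit lies in $U$ if its reduction avoids the reduction of $X\setminus U$.
Orbits with disjoint reductions are disjoint, and an orbit with dense reduction is dense.
This proves the first case.
For the second, it remains to recall that every dense open subset of a variety over $\Fb$ contains a periodic cycle, hence infinitely many, of any given dominant self-map.
This follows from Hrushovski's theorem; see \cite{Var} and \cite[Corollary~2]{Ame}.
\end{proof}

\begin{lemma}\label{lem:prime}
An endomorphism $g$ of degree $e>1$ of a smooth projective curve has a point of exact period $\ell$ for every large prime $\ell$.
\end{lemma}

\begin{proof}
Counted with multiplicity, $g^\ell$ has $e^\ell+O(e^{\ell/2})$ fixed points.
For large primes $\ell$, each fixed point of $g$ has the same multiplicity for $g^\ell$ as for $g$.
Indeed, a multiplier $\lambda\neq1$ has $\lambda^\ell\neq1$, and the $\ell$-th iterate of $u+cu^m+\cdots$ is $u+\ell cu^m+\cdots$.
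\end{proof}

We need three facts on Hilbertian fields, always in the separable sense.

\begin{theorem}\label{thm:hilb}
\leavevmode
\begin{enumerate}
\item Global function fields are Hilbertian \cite[Chapter~13]{FJ}.
\item \textup{(Weissauer)} A proper finite separable extension of a Galois extension of a Hilbertian field is Hilbertian \cite[Theorem~13.9.1]{FJ}.
\item \textup{(Geyer)} If $K$ is Hilbertian and $S$ is a finite set of inequivalent non-trivial absolute values, every separable Hilbert subset of $K^n$ is dense in $\prod_{v\in S}K_v^n$ \cite[Lemma~3.4]{Gey}.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:approx}
Let $Y$ be a geometrically integral variety of positive dimension over a Hilbertian field $K$, and let $n_0$ be the degree of a separable, generically finite, dominant map $Y\dashrightarrow\mathbb{A}^{\dim Y}$.
Let $Y'\to Y$ be finite and surjective, with $Y'$ integral.
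For $v$ in a set $S$ as above, let $\Omega_v$ be a nonempty open set of smooth points of $Y(K_v)$.
Then there is a Zariski-dense set of closed points $y\in Y$ such that:
\begin{enumerate}
\item $K(y)/K$ is separable of degree $n_0$;
\item only one closed point of $Y'$ lies over $y$;
\item for each $v\in S$, some $K$-embedding $K(y)\to K_v$ carries $y$ into $\Omega_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace $Y$ by an arbitrarily small open subset which is finite \'etale over an open subset of affine space, and over which $Y'$ is radicial over a finite \'etale cover $Y''$.
The images of the $\Omega_v$ in affine space are nonempty and open.
By Theorem~\ref{thm:hilb}(3), they contain a common $K$-point whose fibre in $Y''$ is irreducible.
Let $y$ be its fibre in $Y$.
\end{proof}

\section{Totally periodic curves; maps of Frobenius type}\label{sec:special}

In this section $X$ is normal and $\trdeg\bk<\infty$.
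We fix a model as in \ref{set:model} and a valuation ring $O\supseteq A$ with residue field $\Fb$.
The group $\Cl(X_K)$ is finitely generated, by the Mordell--Weil and N\'eron--Severi theorems \cite[Chapter~2, \S7]{Lan}.
The conditions ``$\bk(X)^f=\bk$'' and ``$f$ is of Frobenius type'' are unchanged when $f$ is replaced by an iterate; for the first, take symmetric functions along a finite orbit in $\bk(X)$.

Call a curve $V$ \emph{special} if $(f^r)^*V=p^aV$ for some $r\geq1$ and $a\geq0$.

\begin{lemma}\label{lem:special}
Assume that $\bk(X)^f=\bk$ and that $f$ is not of Frobenius type.
After replacing $f$ by an iterate, there are finitely many non-constant $\varphi_i\in\bk(X)$, with $\varphi_i\circ f=\varphi_i^{Q_i}$ and $Q_i>1$, such that on all but finitely many special curves one of the $\varphi_i$ is constant (possibly infinite).
If $d=1$, there are only finitely many special curves.
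\end{lemma}

\begin{proof}
For a special curve $V$ put $\rho(V)=p^{a/r}$.
The degree of $f^r$ on $V$ is $d^r/p^a$, so $\rho$ takes finitely many values by Lemma~\ref{lem:num}(3).
After iterating $f$, these values are integral powers of $p$.
Fix a value $\rho$ taken by infinitely many curves.
For such a curve, the divisor
\[
Z=\sum_{i=0}^{r-1}\rho^{\,r-1-i}(f^i)^*V
\]
is supported on the cycle of $V$ and satisfies $f^*Z=\rho Z$.
Taking norms down to $K$, we get nonzero effective divisors $Z_1,Z_2,\dots$ on $X_K$, without common components, which satisfy the same equation and contain all these curves.
We may suppose that $Z_1,\dots,Z_b$ span the same subspace of $\Cl(X_K)\otimes\mathbb{Q}$ as all the $Z_j$.
For $j>b$ there is then a function $\psi_j$ whose divisor is a positive multiple of $Z_j$ plus a combination of $Z_1,\dots,Z_b$.
It satisfies $\psi_j\circ f=c_j\psi_j^\rho$ with $c_j\in\bk^*$.

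Suppose that $\rho=1$.
Three of the $\psi_j$ are algebraically dependent; take a relation between them with as few monomials as possible.
All its monomials have the same eigenvalue under $f^*$, since otherwise we could shorten it.
The quotient of two of them is invariant and has nonzero divisor, a contradiction.
This covers the case $d=1$.

Hence $\rho>1$, and we can rescale the $\psi_j$ so that $c_j=1$.
As $f$ is not of Frobenius type, each $\psi_j$ is algebraic over $\bk(\psi_{b+1})$.
The valuation along a component of $Z_j$, $j>b$, is non-trivial on $\bk(\psi_j)$, hence on $\bk(\psi_{b+1})$.
So $\psi_{b+1}$ is constant on that component.
We take one such function for each $\rho$.
\end{proof}

\begin{proposition}\label{prop:easy}
Assume that $\bk(X)^f=\bk$, that $f$ is not of Frobenius type, and that $d\leq\delta$ or $d_s=1$.
Then $f$ has the DO-property.
\end{proposition}

\begin{proof}
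Apply Lemma~\ref{lem:special}.
Let $U$ be a dense open set on which the $\varphi_i$ are regular and which avoids the finitely many remaining special curves.
Let $\bar o\in\overline X$ be a smooth periodic point whose cycle avoids the reduction of $X\setminus U$.
By Lemma~\ref{lem:crit}, it suffices to lift $\bar o$ to a point $x$ with dense orbit.
The orbit of any lift lies in $U$.

\smallskip\noindent
\textbf{Case A.} $\delta=1$.
Then $f$ is an automorphism, and it lifts to the minimal resolution.
We claim that its periodic points are not dense.
If the lift has finite order on $N^1$, it lies in an algebraic group of automorphisms.
By Rosenlicht's theorem the Zariski closure of $\langle f\rangle$ has an open orbit, which contains no periodic point.
Otherwise the lift is parabolic, and preserves a fibration over a curve by Gizatullin's theorem, valid in every characteristic \cite[Theorem~2.7]{XY}.
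The automorphism of the base has infinite order, hence at most two periodic points.
The claim follows.
We may therefore choose $U$ without periodic points and disjoint from all periodic curves, as these are special.
Then every orbit in $U$ is dense.

\smallskip\noindent
\textbf{Case B.} $\delta>1$.
We use heights on $\bk$ relative to an algebraically closed subfield over which $\bk$ has transcendence degree one; let $h$ be an ample height on $X$.
We argue as in \cite{KS}.
After enlarging $K$, the class $D$ of Lemma~\ref{lem:num} lifts to the generalised $\delta$-eigenspace $E$ of $f^*$ in the finite-dimensional space $\Pic(X_K)\otimes\mathbb{R}$.
Weil heights give a map $h_E\colon X(\bk)\to E^*$ with $h_E\circ f=Jh_E+O(1)$, where $J$ has the single eigenvalue $\delta$.
The limit $\hat h=\lim_j J^{-j}h_E\circ f^j$ satisfies $\hat h=h_E+O(1)$ and $\hat h\circ f=J\hat h$.
Consequently, if $h_D(x)$ is large enough, then
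\begin{equation}\label{eq:growth}
\liminf_{j\to\infty}h(f^j(x))^{1/j}\geq\delta .
\end{equation}
Through a lift of $\bar o$, take an ample curve $C$ on which no $\varphi_i$ is constant.
Every ball in $\bk$ contains elements of arbitrarily large height, so $C$ contains lifts of $\bar o$ of arbitrarily large height.
Since $D\cdot C>0$, we find a lift $x$ satisfying \eqref{eq:growth} and $\varphi_i(x)\notin\Fb$ for all $i$.

If the orbit of $x$ is not dense, infinitely many of its points lie on a curve $V$ of some period $r$.
This curve is special.
That is clear if $d_s=1$.
If $d\leq\delta$, then \eqref{eq:growth} shows that the return map has degree at least $\delta^r\geq d^r$, whence $(f^r)^*V=V$.
So some $\varphi_i$ is constant on $V$.
But the values $\varphi_i(f^j(x))=\varphi_i(x)^{Q_i^j}$ are distinct, a contradiction.
\end{proof}

\begin{proposition}\label{prop:frob}
If $f$ is of Frobenius type and $\trdeg\bk\geq2$, then $f$ has the DO-property.
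\end{proposition}

\begin{proof}
We may assume that $m=1$ in the definition.
Let $U$ be a dense open set on which $\varphi=(\varphi_1,\varphi_2)$ is finite and flat over its image, and take $\bar o$ as in the previous proof.
The images under $\varphi$ of the lifts of $\bar o$ fill a product of two balls.
No ball lies in a proper subfield of $\bk$.
So some lift $x$ has $\varphi_1(x),\varphi_2(x)$ algebraically independent over $\F_p$.
Distinct monomials $\mu_1,\dots,\mu_n$ in these two elements are linearly independent over $\F_Q$, and the Moore determinant $\det(\mu_i^{Q^{j-1}})$ is nonzero.
Thus no nonzero polynomial vanishes at all the points $\varphi(f^j(x))$.
Lemma~\ref{lem:crit} applies.
\end{proof}

\section{Periodic curves of int-amplified endomorphisms}\label{sec:curves}

We shall prove Theorem~\ref{thm:intamp} by contradiction.
The following assumptions remain in force until its proof.

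\begin{setup}[\textbf{Standing assumptions}]\label{set:main}
The surface $X$ is normal, $\trdeg\bk=1$, and $f$ is int-amplified with $d_s>1$, but \emph{$f$ does not have the DO-property}.

Take a model as in \ref{set:model} over a smooth affine curve $T=\Spec A$.
We regard closed points $v\in T$ as valuations with $v(K_v^*)=\mathbb{Z}$.
For $\bar o\in\cX_v^\circ(\Fb)$, let $\DD(\bar o)$ be the set of points of $X(\Kb_v)$ reducing to $\bar o$; it is an open unit bidisc.
Fix $v_0\in T$ and an embedding $\bk\subset\Kb_{v_0}$.
By Lemma~\ref{lem:crit}, there is a periodic point $\bar o_0\in\cX_{v_0}(\Fb)$, with cycle in $\cW$, such that no $\bk$-point of $\DD(\bar o_0)$ has a dense orbit.
We may replace $K$ by a finite extension at any time, and we assume that $\bar o_0$ is $\F_{v_0}$-rational.

For a suitable ample height we have $h\circ f\geq(1+\epsilon)h-O(1)$.
So the preperiodic points have bounded height, and by Northcott's theorem only finitely many have a given degree over $K$.

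A \emph{test point} is a non-preperiodic point $x\in X(K^{\mathrm{sep}})\cap\DD(\bar o_0)$.
It is \emph{$N$-generic} if $f^{-N}(x)$ consists of $d_s^N$ points, all conjugate over $K(x)$.
Let $n_0$ be the integer of Lemma~\ref{lem:approx} for $X_K$.
Given $v\neq v_0$ and a nonempty open set $\Omega$ of smooth points of $X(K_v)$, a \emph{test point in $\Omega$} is a test point $x$ of degree at most $n_0$ over $K$, together with an embedding $K(x)\subset K_v$ carrying $x$ into $\Omega$.
By Lemma~\ref{lem:approx}, for every $N$ the $N$-generic test points in $\Omega$ are Zariski-dense.
\end{setup}

The orbit of a test point $x$ is infinite and not dense.
The curves in its closure form a cycle $(V_i)_{i\in\mathbb{Z}/r}$, which we number so that $f^j(x)\in V_j$ for large $j$.
Each $V_i$ is the closure of a set of $K(x)$-points, so it is defined over $K(x)$.
We use this notation whenever a test point has been chosen.

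\begin{lemma}\label{lem:orbit}
Let $x$ be a test point and $Z=\bigcup_iV_i$.
\begin{enumerate}
\item $x\in V_0$, and $Z$ has only one branch at each point of the orbit of $x$.
\item If $x$ is $N$-generic, then $f^{-N}(x)\subset V_{-N}$, and $f^N\colon V_{-N}\to V_0$ has separable degree $d_s^N$.
\item If $f$ is separable, then $Z$ is smooth along the orbit of $x$, and $r$ divides $r_0p^j$ for some $j$, where $r_0$ depends only on $\bar o_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $n$ be the period of $\bar o_0$, put $E=K_{v_0}(x)$, and let $R$ be the completed local ring of $\cX_{O_E}$ at $\bar o_0$.
By the choice of $\cW$, the map $f^{nr}$ induces a finite universal homeomorphism $F$ of $\Spec R$.
The closure of $V_0$ cuts out a closed set $\Gamma\subset\Spec R$ with $F(\Gamma)\subseteq\Gamma$.
The descending chain $F^j(\Gamma)$ stabilises, so $F(\Gamma)=\Gamma$.
Therefore
\begin{equation}\label{eq:bij}
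f^{nr}\text{ is a bijection of }\DD(\bar o_0)\text{ which maps }V_0\cap\DD(\bar o_0)\text{ onto itself.}
\end{equation}
In particular $x\in V_0$.
The orbit of $x$ lies in $\cW$, so $f$ maps distinct branches of $Z$ at $f^j(x)$ to distinct branches at $f^{j+1}(x)$.
Since the orbit is infinite and $Z$ has finitely many singular points, there is always just one branch.

(2) The set $f^{-N}(x)\cap V_{-N}$ is nonempty and stable under conjugation over $K(x)$, so it is all of $f^{-N}(x)$.
The unique point of $\tV_0$ above $x$ thus has at least $d_s^N$ preimages in $\tV_{-N}$.
No point of the normal surface $X$ has more preimages than that.

(3) Now $f$ is \'etale along the orbit, so $\dim T_{f^j(x)}Z$ does not decrease with $j$.
This gives smoothness as in (1).
The automorphisms of the local $O_{v_0}$-algebra $O_{v_0}[[y_1,y_2]]$ that are trivial on $\mathfrak m/\mathfrak m^2$ form a pro-$p$ group of finite index.
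Hence $f^{r_0p^j}(x)\to x$ as $j\to\infty$, for some $r_0$ independent of $x$.
As $x$ lies on no $V_i$ other than $V_0$, we get $r\mid r_0p^j$ for large $j$.
\end{proof}

Let $V$ be any periodic curve.
Fix $v\in T$ and an embedding $\bk\subset\Kb_v$.
If $V$ is defined over a finite extension $E$ of $K_v$, let $\cV_E$ be the normalisation of its closure in $\cX_{O_E}$.
The return map $g$ extends to a finite endomorphism of $\cV_E$.

\begin{lemma}\label{lem:irred}
The special fibre of $\cV_E$ is irreducible.
Moreover, $\cV_E$ is the only normal projective model of its generic fibre to which $g$ extends as a finite map.
\end{lemma}

\begin{proof}
Take any such model, with special fibre $C=\sum m_iC_i$.
The map $g$ permutes the $C_i$, and after iteration it fixes them.
From $g^*C=C$ we get $g^*C_i=C_i$.
For Mumford's intersection product this gives $C_i^2=(\deg g)\,C_i^2$.
By Lemma~\ref{lem:num}(3), $C_i^2=0$.
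As $C$ is connected, Zariski's lemma shows that it is irreducible.

Given two such models, apply this to the normalised graph of the birational map between them.
Its special fibre is irreducible, so both projections are finite and birational, hence isomorphisms.
\end{proof}

By a \emph{form} we mean a homogeneous polynomial $s$ with coefficients in $A$ that does not vanish identically on $X$.
We evaluate it at $z\in X(\Kb_v)$ using integral coordinates, one of which is a unit.
If $s|_V\neq0$, let $\zeta_V(s)\geq0$ be the order of $s$ along the special fibre of $\cV_E$, divided by the order of a uniformiser of $K_v$.
This number does not depend on $E$.
Since $\cV_E$ is normal,
\begin{equation}\label{eq:max}
v(s(z))\geq\zeta_V(s)\qquad\text{for all }z\in V(\Kb_v).
\end{equation}

\begin{lemma}\label{lem:liou}
For every form $s$ there is a constant $c(s)$ with the following property.
If $V$ is a periodic curve defined over a finite extension $L/K$ and $s|_V\neq0$, then for every $v\in T$ and every embedding,
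\[
\zeta_V(s)\deg v\leq c(s)\,[L:K].
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:prime}, there is a periodic point $z\in V$ with $s(z)\neq0$.
Let $h$ be the height given by the projective embedding.
By the product formula, $(\deg s)\,h(z)$ is the sum, over the places $w$ of $K$, of $\deg w$ times the average of $w(s(\tau z))$ over the $K$-embeddings $\tau\colon L(z)\to\Kb_w$.
The terms with $w\in T$ are non-negative.
The finitely many others are bounded below in terms of $s$.
For $w=v$, a proportion at least $1/[L:K]$ of the $\tau$ extend the given embedding of $L$, and \eqref{eq:max} applies to these.
Since periodic points have bounded height, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:good}
Let $V$ be a periodic curve, defined over $K_v$, whose return map has separable degree greater than one.
Put $Q=\#\F_v$.
\begin{enumerate}
\item For large $E$, the model $\cV_E$ is smooth over $O_E$, of genus at most one.
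\item The geometrically unibranch points of $V(K_v)$ have at most $Q+1+2\sqrt Q$ distinct reductions in $\cX_v$.
\item Suppose that the normalisation of $V$ over $K_v$ is smooth and has five $K_v^{\mathrm{ur}}$-points with distinct reductions in $\cX_v$.
Then $\cV_{K_v}$ is smooth over $O_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the Hurwitz formula, the geometric genus is at most one.
For large $E$ the generic fibre is smooth, and the special fibre is geometrically reduced by the reduced fibre theorem \cite{BLR}.
It is geometrically irreducible by Lemma~\ref{lem:irred}.
In genus zero it is therefore smooth.

In genus one, suppose that $\tV$ is a Tate curve.
Then $g$ is a translate of multiplication by an integer $m$ with $|m|\geq2$.
The special fibre defines a point of the Berkovich curve of $\tV$ which is its own unique preimage under $g$.
This point is thus fixed by all translations by $m$-torsion points, and so is its retraction to the skeleton.
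But one of these translations rotates the skeleton non-trivially.
Hence $\tV$ has potentially good reduction.
The map $g$ is finite on the smooth model, which equals $\cV_E$ by Lemma~\ref{lem:irred}.

(2) A Frobenius element of $\Aut(\Kb_v/K_v)$ acts on the smooth geometric special fibre in (1), and defines an $\F_v$-structure on it.
Each point in question has a unique lift to $\tV(\Kb_v)$, whose reduction is rational for this structure.
Apply the Hasse--Weil bound.

(3) Smoothness can be checked over $K_v^{\mathrm{ur}}$.
The five points have distinct reductions in the smooth model of (1).
In genus zero, choose a coordinate in which three of them are $0,1,\infty$.
The corresponding model $\PP^1$ becomes $\cV_E$ after base change.
So $g$ extends to it as a finite map, and Lemma~\ref{lem:irred} applies.
In genus one, inertia acts on the special fibre of $\cV_E$ by automorphisms fixing five points.
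A non-trivial automorphism of a curve of genus one has at most four fixed points.
Thus inertia acts trivially, and $\tV$ has good reduction over $K_v^{\mathrm{ur}}$ by \cite[\S2]{ST}.
Lemma~\ref{lem:irred} applies again.
\end{proof}

\begin{lemma}\label{lem:semi}
Let $v\neq v_0$, and let $\bar o\in\cX_v^\circ(\Fb)$ be fixed by $f^n$.
Then the differential of $f^n|_{\cX_v}$ at $\bar o$ is invertible or nilpotent.
\end{lemma}

\begin{proof}
Suppose that it has exactly one nonzero eigenvalue.
We may assume that $\bar o$ is $\F_v$-rational.
Let $R$ be the completed local ring of $\cX$ at $\bar o$, and $F=(f^n)^*$.
The local $O_v$-endomorphisms of $R$ form a profinite monoid, so $F^{k!}$ converges to an idempotent $\varepsilon$.
It has rank one on the cotangent space of $\cX_v$ at $\bar o$.
Hence $R=O_v[[z,y]]$ with $\varepsilon(z)=z$ and $\varepsilon(y)=0$.
Since $F$ commutes with $\varepsilon$, we have $F(z)=\theta(z)\in O_v[[z]]$.
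The series $\theta$ is invertible under composition, because $\theta^{k!}(z)\to z$.

Let $x=(a,b)$ be a test point in $\DD(\bar o)\cap X(K_v)$.
We claim that $V_0$ contains one of the discs $\{y=0\}$ and $\{z=a\}$.
A nonzero series in one variable over $O_v$ has finitely many zeros in the open unit disc, so it suffices to find infinitely many points of $V_0$ on one of them.
If $a$ is $\theta$-periodic, infinitely many of the points $f^{jnr}(x)$ lie on $\{z=a\}$.
Otherwise $V_0$ contains the distinct points
\[
(\theta^{jr}(a),0)=\lim_{k\to\infty}f^{n(k!+jr)}(x),\qquad j\geq0 .
\]
This proves the claim.

At most one curve contains $\{y=0\}$, and we take our test points outside its conjugates.
A first test point gives a curve containing a disc $\{z=a'\}$, with $a'\in O_v$.
Let $s$ be a form vanishing on this curve; after dehomogenising, $s\in(z-a')R$.
Now take a second test point $x=(a,b)$ with $s(x)\neq0$ and $v(a-a')>c(s)n_0$.
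The disc $\{z=a\}$ gives a dominant morphism from $\Spec O_v[[y]]$ to the model of its curve $V_0$.
The generic point of the special fibre of the disc has non-closed image in $\cX_v$, so it maps to the generic point of the special fibre of that model.
Hence $\zeta_{V_0}(s)$ is the least valuation of a coefficient of $s(a,y)$, which is at least $v(a-a')$.
This contradicts Lemma~\ref{lem:liou}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:intamp} and \ref{thm:main} and Corollary~\ref{cor:all}}

We keep the assumptions of \ref{set:main}.

\begin{proposition}\label{prop:sep}
The map $f$ is separable.
\end{proposition}

\begin{proof}
Otherwise the differential $df$, taken relative to $T$, has rank at most one.

\smallskip\noindent
\textbf{Case A.} $d(f^2)\neq0$.
For a general $v\in T$ there is a periodic cycle in $\cX_v^\circ$ along which $d(f^2)$ does not vanish (see the proof of Lemma~\ref{lem:crit}).
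Along this cycle $df$ has rank one, and it is injective on the image of the preceding differential.
So the differential of the first return is neither invertible nor nilpotent, contrary to Lemma~\ref{lem:semi}.

\smallskip\noindent
\textbf{Case B.} $d(f^2)=0$.
By Lemma~\ref{lem:transfer}, we may replace $f$ by $f^2$ and assume that $df=0$.

We first show that, \emph{for every test point, $V_0$ is fixed by the inertia group at $v_0$}.
Let $V'$ be a conjugate of $V_0$ under inertia, and write $\DD=\DD(\bar o_0)$, with coordinates $y_1,y_2$ and the maximum norm.
Put
\[
\rho=\sup_{a\in V_0\cap\DD}\operatorname{dist}(a,V'\cap\DD).
\]
Let $u\in O_E[[y_1,y_2]]$ be a local equation of the closure of $V'$, for a large finite $E/K_{v_0}$.
The closures of $V_0$ and $V'$ have the same special fibre as sets.
So a power of $u$ is divisible by a uniformiser modulo the ideal of $V_0$, and $|u|\leq\eta$ on $V_0\cap\DD$ for some $\eta<1$.
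After a change of coordinates, Weierstrass preparation makes $u$ a unit times a distinguished polynomial in $y_2$, of some degree $b$.
Thus $\rho\leq\eta^{1/b}<1$.
On the other hand, the map $F=f^{nr}$ of \eqref{eq:bij} is given by integral series in $y_1^p,y_2^p$, so that $|F(a)-F(a')|\leq|a-a'|^p$.
It preserves $V'$ and maps $V_0\cap\DD$ onto itself.
Hence $\rho\leq\rho^p$.
So $\rho=0$ and $V'=V_0$.

By the Lang--Weil estimate, there is $v\neq v_0$ such that
\[
m:=\#\cX_v^\circ(\F_v)>Q+1+2\sqrt Q,\qquad Q=\#\F_v .
\]
By weak approximation, choose a separable extension $K'/K$ of degree $m$ which is totally ramified at $v_0$ and totally split at $v$.
Let $Y$ be the Weil restriction of $X_{K'}$ to $K$, with its induced endomorphism $f_Y$.
Then $Y(K_{v_0})=X(K'\otimes K_{v_0})$ and $Y(K_v)=X(K_v)^m$.
Let $\Omega_{v_0}$ consist of the points reducing to $\bar o_0$, and $\Omega_v$ of the tuples whose reductions enumerate $\cX_v^\circ(\F_v)$.
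Apply Lemma~\ref{lem:approx} to these sets and to the composite of $f_Y\colon Y_{K'}\to Y_{K'}$ with $Y_{K'}\to Y$.

We obtain a field $L$, embedded in both $K_{v_0}$ and $K_v$, and a point $x\in X(LK')$.
By Northcott's theorem we can take $x$ non-preperiodic, and then it is a $1$-generic test point.
The extension $LK'/L$ has degree $m$ and is totally ramified at the chosen place above $v_0$.
So the inertia group there permutes its embeddings transitively.
By the first step, $V_0$ is defined over $L$.
It therefore contains all conjugates of $x$ over $L$, and is unibranch at each of them.
Under $L\subset K_v$ these become $m$ points of $V_0(K_v)$ with distinct reductions.
The return map of $V_0$ has separable degree greater than one, by Lemma~\ref{lem:orbit}(2).
This contradicts Lemma~\ref{lem:good}(2).
\end{proof}

\begin{lemma}\label{lem:pcf}
Let $V$ be a curve of period $q$ such that $f^q$ is \'etale at some point of $V$.
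Then all critical points of its return map $g$ are preperiodic.
\end{lemma}

\begin{proof}
Suppose that a critical point has infinite orbit.
As $g$ is separable and ramified, $\tV\cong\PP^1$.
Enlarge $K$ so that $g$ and the normalisation $\nu\colon\PP^1\to V$ are defined over $K$, the critical point being $0$.

\smallskip\noindent
\textbf{Step 1.} \emph{The point $0$ is periodic modulo infinitely many places.}
Otherwise the zeros of the functions $g^j(0)\in K$, for large $j$, lie in a finite set $S$ of places.
Their degrees tend to infinity by Northcott's theorem, so there are $v_j\in S$ with $v_j(g^j(0))\to\infty$.
Among any $\#S+1$ consecutive indices, two give the same place.
We thus find $v\in S$, an integer $i\geq1$, and a sequence of indices $j$ along which both $g^j(0)$ and $g^{j+i}(0)$ tend to $0$ in $K_v$.
By continuity $g^i(0)=0$, a contradiction.

\smallskip\noindent
\textbf{Step 2.} \emph{There is an attracting periodic point with invertible differential.}
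Let $\Sigma\subset\PP^1(\bk)$ be the finite set of points $u$ such that $X$ is singular at $\nu(u)$, or $d\nu_u=0$, or $f^q$ is not \'etale at $\nu(u)$.
For almost all $v$, the map $g$ has good reduction, $\nu$ extends over $O_v$, and outside the reduction of $\Sigma$ the reduced map $\bar\nu$ has nonzero differential and values in $\cX_v^\circ$.
Choose such a $v\neq v_0$ modulo which $0$ is periodic.
Since $0$ itself is not periodic, we can make this period $j$ larger than $\#\Sigma$ and than the periods of all periodic points in $\Sigma$.

Some point $\bar u$ of the reduced cycle lies outside the reduction of $\Sigma$.
The cycle is critical, so by Hensel's lemma $\bar u$ lifts to a point $u\in\PP^1(K_v)$ of period $j$.
The cycle of $u$ avoids $\Sigma$.
Put $o=\nu(u)$ and $n=qj$.
Then $d(f^n)_o$ is invertible, while its reduction kills the tangent line of $\bar\nu$ at $\bar u$.
By Lemma~\ref{lem:semi}, the reduction is nilpotent.
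Hence the eigenvalues satisfy $0<|\lambda_2|\leq|\lambda_1|<1$, and every $f^n$-orbit in $\DD(\bar o)$ converges to $o$.

\smallskip\noindent
\textbf{Step 3.} \emph{The periodic curves through $o$ have bounded period.}
The only possible resonance is $\lambda_2=\lambda_1^m$.
The formal Poincar\'e--Dulac normal form of $f^n$ at $o$, which exists in any characteristic, is therefore
\[
(y_1,y_2)\longmapsto(\lambda_1y_1,\ \lambda_2y_2+cy_1^m),
\]
where $m\geq1$, and $c=0$ unless $\lambda_2=\lambda_1^m$.
Its $p$-th iterate is linear and diagonal.
So for some multiple $N$ of $n$, the germ of $f^N$ generates a Zariski-dense subgroup of a connected diagonal torus.
The stabiliser in this torus of the formal germ of a periodic curve is Zariski-closed and contains a positive power of $f^N$.
It is thus the whole torus, and the period of the curve divides $N$.

Finally, take an $N$-generic test point in $\DD(\bar o)\cap X(K_v)$.
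By Step 2, its curve $V_0$ contains $o$, so $V_{-N}=V_0$.
By Lemma~\ref{lem:orbit}(2), $f^N$ has degree $d^N$ on $V_0$.
This contradicts Lemma~\ref{lem:num}(3).
\end{proof}

Let $P$ be the set of preperiodic points of $X$ of degree at most $2dn_0$ over $K$.
It is finite, stable under conjugation, and satisfies $f(P)\subseteq P$.

\begin{lemma}\label{lem:branch}
Let $x$ be a test point of degree at most $n_0$.
Then the normalisations $\tV_i$, taken over $K(x)$, are smooth, and for every $N$ the branch points of $\tV_{-N}\to\tV_0$ lie over $P$.
\end{lemma}

\begin{proof}
The return map $g$ of $V_i$ is separable of degree $e>1$.
The Hurwitz formula for normal curves \cite[Theorem~7.4.16]{Liu} shows that the arithmetic genus of $\tV_i$ is at most one, and independent of $i$.
If it is zero, the geometrically integral curve $\tV_i$ is smooth.
If it is one, then $g$ is \'etale.
Each geometric singular point would have $e$ singular preimages, so again there is none.

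The different of $\tV_i\to\tV_{i+1}$ has degree at most $2d-2$.
So the critical points of this map have degree less than $2d$ over $K(x)$.
They are critical for $g$, hence preperiodic by Lemma~\ref{lem:pcf}.
They therefore lie over $P$, and so do their forward images.
\end{proof}

\begin{proposition}\label{prop:qe}
The map $f$ is \'etale in codimension one.
\end{proposition}

\begin{proof}
Suppose that $f$ is not \'etale along a curve $C$.
We choose $N\geq3$ and $a\in C(\bk)$ such that $a$ and $b=f^N(a)$ are smooth points of $X$, $b\notin P$, and one of the following holds:
\begin{enumerate}
\item[(i)] $f^3$ is \'etale over $b$;
\item[(ii)] $b$ is periodic, and its period is divisible by a prime $\ell\geq5$ not dividing $r_0p$.
\end{enumerate}
If $C$ is not preperiodic, take $N$ such that $f^N(C)$ is not in the branch locus of $f^3$; a general $a$ gives (i).
If $C$ is preperiodic, take $N$ such that $f^N(C)$ is periodic; Lemma~\ref{lem:prime} gives (ii).

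Let $s$ be a form such that $f^N\colon\cX\to\cX$ is \'etale over $\{s\neq0\}$.
By Chebotarev's theorem, for infinitely many $v\in T$ there is an embedding $\bk\subset\Kb_v$ for which $\bar a$ is $\F_v$-rational.
Choose such a $v\neq v_0$ with $\deg v>c(s)n_0$.
Discarding finitely many places, we may assume that $\bar a,\bar b\in\cX^\circ$, that $\bar b$ is not the reduction of a point of $P$, and that (i) or (ii) persists for $\bar b$.

The differential of $f^N|_{\cX_v}$ at $\bar a$ is not surjective.
Write $f^N$ as a pair $F$ of integral power series in coordinates at $\bar a$ and $\bar b$.
Let $t$ be a uniformiser of $K_v$, and take $\xi\in O_v^2$ whose reduction is outside the image of this differential.
Let $\Omega$ be the set of $K_v$-points congruent to $F(0)+t\xi$ modulo $t^2$.
The map $\DD(\bar a)\to\DD(\bar b)$ is finite, hence surjective.
But $F(ty)\equiv F(0)+t\,dF_0(y)\pmod{t^2}$ for integral $y$.
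Therefore
\begin{equation}\label{eq:ram}
\text{every point of $\Omega$ has a preimage under $f^N$ which is not defined over $K_v^{\mathrm{ur}}$.}
\end{equation}

Take an $N$-generic test point $x$ in $\Omega$ with $s(x)\neq0$.
Write $\cV_i$ for the model of $V_i$ over $O_v$.
We claim that $\cV_0$ is smooth.
By Lemmas~\ref{lem:branch} and \ref{lem:good}(3), it suffices to find five $K_v^{\mathrm{ur}}$-points of $\tV_0$ with distinct reductions in $\cX_v$.
In case (ii), Lemma~\ref{lem:orbit}(3) gives $\ell\nmid r$, and we take the points $f^{jr}(x)$ with $0\leq j\leq4$.
In case (i), the $d^3\geq8$ points of $f^{-3}(x)$ are defined over $K_v^{\mathrm{ur}}$ and have distinct reductions.
They lie on $V_{-3}$ by Lemma~\ref{lem:orbit}(2).
They are smooth on it, because $f^3$ is \'etale there and $V_0$ is smooth at $x$.
So $\cV_{-3}$ is smooth.
By Hensel's lemma all closed points of its special fibre lift to $K_v^{\mathrm{ur}}$-points, and their images under $f^3$ provide what we need.
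The claim follows.

In particular $\zeta_{V_0}(s)$ is an integer.
It is less than one by Lemma~\ref{lem:liou}, hence zero.
So the generic point of the special fibre of $\cV_0$ maps into $\{s\neq0\}$.
The finite map $\cV_{-N}\to\cV_0$ is thus \'etale over this point.
By Lemma~\ref{lem:branch} and the choice of $v$, its horizontal branch divisor does not meet the section $x$.
Since $\cV_0$ is regular and $\cV_{-N}$ is normal, purity of the branch locus shows that the map is \'etale over this section.
As $f^{-N}(x)\subset V_{-N}$, all points of $f^{-N}(x)$ are defined over $K_v^{\mathrm{ur}}$.
This contradicts \eqref{eq:ram}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intamp}]
By Lemma~\ref{lem:transfer}, we may assume that $X$ is normal.
Since $X$, $f$ and any given open set are defined over a finitely generated field, we may assume that $\trdeg\bk<\infty$.
Take a model as in \ref{set:model} on whose fibres $f$ remains int-amplified, and a valuation ring $O\supseteq A$ whose residue field has transcendence degree one.
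By Lemma~\ref{lem:crit}(1), we are reduced to the case $\trdeg\bk=1$.
Suppose that $f$ does not have the DO-property.
Then \ref{set:main} applies, and $f$ is \'etale in codimension one by Proposition~\ref{prop:qe}.

\smallskip\noindent
\textbf{Step 1.} \emph{We may assume that $f$ is Galois, and \'etale outside a finite set $\Delta$ with $f^{-1}(\Delta)=\Delta$.}
Let $\Pi$ be the \'etale fundamental group of the smooth locus $U$ of $X$.
A general hyperplane section is a smooth projective curve in $U$.
Its preimage in any connected finite \'etale cover of $U$ is ample on the normalisation of $X$ in that cover, hence connected.
So $\Pi$ is a quotient of the fundamental group of this curve, and is topologically finitely generated.
In particular it has finitely many open subgroups of each index.

By purity, $f^{-1}(U)\to U$ is finite \'etale and $\pi_1(f^{-1}(U))=\Pi$.
Thus $f$ induces an injective endomorphism $\phi$ of $\Pi$ whose image has index $d$.
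Let $\Pi'$ be the intersection of the kernels of all continuous homomorphisms from $\Pi$ to a symmetric group $\mathfrak S_m$.
It is open and normal, and $\phi(\Pi')\subseteq\Pi'$.
For large $m$, it is contained in $\phi(\Pi)$ and meets trivially those inertia groups over singular points of $X$ that are finite.
The map $f$ lifts to the normal finite cover of $X$ defined by $\Pi'$.
The lift is Galois, because $\phi(\Pi')$ is normal in $\phi(\Pi)\supseteq\Pi'$.
By Lemma~\ref{lem:transfer}, we may replace $X$ by this cover and make the choices of \ref{set:main} anew.

Now every inertia group in $\Pi$ is trivial or infinite.
Let $\Delta$ be the finite set of points with infinite inertia.
Up to conjugacy, $\phi$ identifies the inertia group at $y$ with an open subgroup of the inertia group at $f(y)$.
So $f^{-1}(\Delta)=\Delta$, and $f$ is \'etale outside $\Delta$.

\smallskip
Let $M_N/K(X)$ be the Galois closure of the extension defined by $f^N$.
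Put $M=\bigcup_NM_N$, and let $K_\infty$ be the algebraic closure of $K$ in $M$.
The geometric monodromy group $G=\Gal(M/K_\infty(X))$ is a quotient of $\Pi$.
Write $G_N$ for its image in $\Gal(M_N/K(X))$.

\smallskip\noindent
\textbf{Step 2.} \emph{The maximal open subgroups of $G$ have bounded index.}
If the Galois group $\Lambda$ of $f$ is a $p$-group, then $G$ is a pro-$p$ group and this is clear.
Assume that $\Lambda$ is not a $p$-group, and fix $N\geq1$.
Lemma~\ref{lem:approx}, applied to the normalisation of $X_K$ in $M_N$, gives an $N$-generic test point $x$ such that the Galois group of $f^{-N}(x)$ over $K(x)$ is $\Gal(M_N/K(X))$.

We claim that $\tV_{-N}\to\tV_0$ is Galois over $\bk$, with an abelian group $B$ generated by two elements.
In genus one this holds, since the map is a separable isogeny for suitable origins.
In genus zero, let $\Delta_i\subset\tV_i$ be the preimage of $\Delta$.
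Each $\Delta_i$ is the full preimage of $\Delta_{i+1}$, so these sets have the same cardinality.
The maps $\tV_i\to\tV_{i+1}$ are totally ramified on $\Delta_i$ and \'etale elsewhere.
By the Hurwitz formula, the cardinality is one or two.
If it were one, then, as $V_{-1}=f^{-1}(V_0)$, the group $\Lambda$ would act freely on $\tV_{-1}\setminus\Delta_{-1}\cong\mathbb{A}^1$.
It would consist of translations and be a $p$-group.
So the cardinality is two, and our map is $u\mapsto u^{d^N}$ in suitable coordinates.
The claim follows.

The group $B$ has order $d^N$ and acts simply transitively on $f^{-N}(x)$, and the Galois action normalises it.
Hence $G_N$ embeds in $B\rtimes\Aut(B)$.
The subgroups $d^jB$ and the kernels of $\Aut(B)\to\Aut(B/d^jB)$ give a normal series of this group whose factors have order at most $d^4$.
Intersecting with $G_N$, we get such a series for $G_N$.
A maximal subgroup of $G_N$ supplements the last term that it does not contain, so its index is at most $d^4$.
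This bound is independent of $N$.

\smallskip\noindent
\textbf{Step 3.} \emph{Conclusion.}
As $G$ is finitely generated, it has finitely many maximal open subgroups.
So there is $N$ such that no proper closed subgroup of $G$ surjects onto $G_N$.

All iterates of $f$ are \'etale over the generic point of the reduced fibre $\cX_{v_0}$.
Thus the Galois extension $K_\infty/K$ is unramified at $v_0$, and it has a proper finite separable extension $K_1\subset\bk$.
By Theorem~\ref{thm:hilb}(2), $K_1$ is Hilbertian.
Apply Lemma~\ref{lem:approx} over $K_1$ to the cover with group $G_N$.
We get $x\in X(K^{\mathrm{sep}})\cap\DD(\bar o_0)$ whose decomposition group in $G$ surjects onto $G_N$, and hence equals $G$.
Consequently, for \emph{every} $j$, the $d^j$ points of $f^{-j}(x)$ are conjugate over $K(x)$.

A periodic point has a preimage over its own field of definition, so $x$ is not periodic.
It is not preperiodic either, since an iterate of $f$ is a bijection of $\DD(\bar o_0)$.
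Thus $x$ is a test point which is $j$-generic for all $j$.
Taking $j=r$ in Lemma~\ref{lem:orbit}(2), the return map of $V_0$ has degree $d^r$.
This contradicts Lemma~\ref{lem:num}(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $X$ is normal.
Suppose that neither (1) nor (2) holds.
If $\trdeg\bk$ is infinite, we replace $\bk$ by an algebraically closed subfield of finite transcendence degree at least two, over which $X$, $f$ and the given open set are defined.
If $f$ is of Frobenius type, (3) follows from Proposition~\ref{prop:frob}.
If not, it follows from Proposition~\ref{prop:easy} when $d\leq\delta$ or $d_s=1$, and otherwise from Lemma~\ref{lem:num}(2) and Theorem~\ref{thm:intamp}.

For the last assertion, note that a function $\varphi$ is regular at $f^m(x)$ whenever $\varphi\circ f^m$ is regular at $x$, because $f^m$ is finite and $X$ is normal.
So in cases (1) and (2), a dense orbit would give a dense orbit of $f$, respectively $f^m$, starting at a point $x$ and contained in the domain of $\psi$, respectively of $(\varphi_1,\varphi_2)$.
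In case (1), this orbit lies in a level set of $\psi$.
In case (2), the point $(\varphi_1(x),\varphi_2(x))$ is a zero of a nonzero polynomial over $\F_p$, and so are all its images under Frobenius.
Both are impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
In characteristic zero this is \cite[Theorem~1.11]{JXZ}.
In characteristic $p$, the degree and the separable degree are invariant under generically finite semiconjugacy.
So a map of Frobenius type is purely inseparable of degree greater than one, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{thebibliography}{Xie21}

\bibitem[Ame]{Ame} E.~Amerik, \emph{Existence of non-preperiodic algebraic points for a rational self-map of infinite order}, Math. Res. Lett. \textbf{18} (2011), 251--256.

\bibitem[AC]{AC} E.~Amerik and F.~Campana, \emph{Fibrations m\'eromorphes sur certaines vari\'et\'es \`a fibr\'e canonique trivial}, Pure Appl. Math. Q. \textbf{4} (2008), 509--545.

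\bibitem[BGR]{BGR} J.~Bell, D.~Ghioca and Z.~Reichstein, \emph{On a dynamical version of a theorem of Rosenlicht}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{17} (2017), 187--204.

\bibitem[BRS]{BRS} J.~Bell, D.~Rogalski and S.~Sierra, \emph{The Dixmier--Moeglin equivalence for twisted homogeneous coordinate rings}, Israel J. Math. \textbf{180} (2010), 461--507.

\bibitem[BLR]{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{Formal and rigid geometry IV. The reduced fibre theorem}, Invent. Math. \textbf{119} (1995), 361--398.

\bibitem[Can]{Can} S.~Cantat, \emph{Invariant hypersurfaces of endomorphisms of projective varieties}, Math. Res. Lett. \textbf{17} (2010), 833--841.

\bibitem[FRL]{FRL} C.~Favre and J.~Rivera-Letelier, \emph{Th\'eorie ergodique des fractions rationnelles sur un corps ultram\'etrique}, Proc. Lond. Math. Soc. \textbf{100} (2010), 116--154.

\bibitem[FJ]{FJ} M.~Fried and M.~Jarden, \emph{Field arithmetic}, third edition, Springer, 2008.

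\bibitem[Gey]{Gey} W.-D.~Geyer, \emph{Galois groups of intersections of local fields}, Israel J. Math. \textbf{30} (1978), 382--396.

\bibitem[GS1]{GS1} D.~Ghioca and S.~Saleh, \emph{Zariski dense orbits for regular self-maps of tori in positive characteristic}, New York J. Math. \textbf{27} (2021), 1274--1304.

\bibitem[GS2]{GS2} D.~Ghioca and S.~Saleh, \emph{Zariski dense orbits for regular self-maps of split semiabelian varieties in positive characteristic}, arXiv:2108.06732.

\bibitem[GS3]{GS3} D.~Ghioca and S.~Saleh, \emph{Zariski dense orbits for endomorphisms of a power of the additive group scheme defined over finite fields}, arXiv:2202.13497.

\bibitem[JXZ]{JXZ} J.~Jia, J.~Xie and D.-Q.~Zhang, \emph{Surjective endomorphisms of projective surfaces: the existence of infinitely many dense orbits}, arXiv:2005.03628.

\bibitem[KS]{KS} S.~Kawaguchi and J.~Silverman, \emph{Dynamical canonical heights for Jordan blocks, arithmetic degrees of orbits, and nef canonical heights on abelian varieties}, Trans. Amer. Math. Soc. \textbf{368} (2016), 5009--5035.

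\bibitem[Lan]{Lan} S.~Lang, \emph{Fundamentals of Diophantine geometry}, Springer, 1983.

\bibitem[Liu]{Liu} Q.~Liu, \emph{Algebraic geometry and arithmetic curves}, Oxford University Press, 2002.

\bibitem[MX]{MX} Y.~Matsuzawa and J.~Xie, \emph{Arithmetic degree and its application to Zariski dense orbit conjecture}, arXiv:2409.06160.

\bibitem[Men]{Men} S.~Meng, \emph{Building blocks of amplified endomorphisms of normal projective varieties}, Math. Z. \textbf{294} (2020), 1727--1747.

\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Lectures on the Mordell--Weil theorem}, third edition, Vieweg, 1997.

\bibitem[ST]{ST} J.-P.~Serre and J.~Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. \textbf{88} (1968), 492--517.

\bibitem[Var]{Var} Y.~Varshavsky, \emph{Intersection of a correspondence with a graph of Frobenius}, J. Algebraic Geom. \textbf{27} (2018), 1--20.

\bibitem[Xie19]{Xie19} J.~Xie, \emph{The existence of Zariski dense orbits for endomorphisms of projective surfaces} (with an appendix in collaboration with T.~Tucker), arXiv:1905.07021.

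\bibitem[Xie21]{Xie21} J.~Xie, \emph{Remarks on algebraic dynamics in positive characteristic}, arXiv:2107.03559.

\bibitem[XY]{XY} J.~Xie and S.~Yang, \emph{Dynamical Mordell--Lang problem for automorphisms of surfaces in positive characteristic}, arXiv:2504.02295.

\bibitem[Xu]{Xu} Z.~Xu, \emph{Potential density for hyper-K\"ahler fourfolds}, arXiv:2612.42794.

\end{thebibliography}

\end{document}
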